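\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{remark*}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\bS}{\mathbb S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
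\newcommand{\fT}{\mathfrak T}
\newcommand{\Xbar}{\overline X}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\et}{\textup{\'et}}

\begin{document}

\title{Hyperbolisation of smooth algebraic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Artin showed that a smooth complex variety is covered by open subsets which are iterated fibrations in affine curves, and hence aspherical. In general, such a subset sees only part of the cohomology. We prove that a single iterated fibration sees all of it, provided that it may map to the variety by an arbitrary morphism. Thus every smooth variety receives a morphism from a smooth affine $K(\pi,1)$ which is split surjective on homology with all local coefficients, and even on stable homotopy.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\textbf{Background and aim.} In 1976, Kan and Thurston proved that every connected space has the homology of an aspherical one (\cite{KT}). Gromov's hyperbolisation, developed by Davis and Januszkiewicz, is a counterpart for manifolds: every closed triangulated manifold receives a map from a closed aspherical manifold which is surjective on homology (\cite{Gromov,DJ}). Both constructions replace simplices by aspherical blocks, an operation which has no meaning for smooth algebraic varieties. The hyperbolisation problem itself does make sense there:
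\begin{quote}
\emph{Given a smooth complex variety $X$, is there a smooth connected aspherical variety $Y$ with a morphism $Y\to X$ which is surjective on homology?}
\end{quote}

The classical result in this direction is local. Artin proved that $X$ has a basis of open subsets which are iterated fibrations in affine curves (\cite{Artin}). These are aspherical, but restriction to any one of them loses information; if $X$ is projective, it kills the top cohomology. Applications of Artin's theorem therefore pass through descent along a cover, as in \cite{Artin} and recently \cite{Kweon}, or through a d\'evissage and semisimplification, as in \cite{Petrov}. In positive characteristic, Achinger proved that every connected affine scheme is an \'etale $K(\pi,1)$ (\cite{Achinger}), so that Jouanolou's trick solves the \'etale version of the problem. His theorem fails over $\C$. There, a conjecture studied by Buonerba and Bogomolov predicts that every projective variety has an alteration which is a tower of smooth \emph{proper} curve fibrations (\cite{BB}). This would answer the question for projective $X$ with rational coefficients. As far as we know, the question has been open in general even with these coefficients.

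We answer it affirmatively, in all dimensions and with integral coefficients. The variety $Y$ that we construct is an iterated fibration in affine curves, it is defined over the same field as $X$, and one choice of $Y$ serves all local systems at once.

\medskip

\textbf{Complements of discriminants.} Let us describe the main tool. Consider the universal family $\cC\to S$ of smooth complete intersection curves of large degree in $X$. If a homology class of degree $k$ on $X$ can be swept out by loops in these curves, then it comes from a class of degree $k-1$ on $S$ with local coefficients, and one can induct on $k$. The difficulty is that $S$ is the complement of a discriminant, and the cycle of curves has to avoid this divisor. For projective $X$, Nori's connectivity theorem compares the rational cohomology of $\cC$ with that of $X\times S$, but for curves it stops at degree $2$ (\cite{Nori}).

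To go further we use Vassiliev's method of resolving discriminants (\cite{Vassiliev}). With this method, Aumonier proved that the space of non-singular algebraic sections of a sufficiently ample vector bundle has, in a range of degrees, the homology of a space of \emph{continuous} sections of a jet bundle (\cite{Aumonier}). Aumonier and Das studied the corresponding spaces of hypersurfaces with marked points (\cite{AD}). We need a variant with parameters and local coefficients, and we prove it directly. When the tangent bundle of $X$ is trivial, a continuous section of the jet bundle is easily made to vanish at a moving point of $X$. It follows that, as far as homology can tell, we can pass a smooth curve through a moving point while the curve stays still in $S$ (Theorem~\ref{lifting}). This is what the induction requires.

\medskip

\textbf{Main results.} Let $F$ be a subfield of $\C$. By a \emph{polycurve} we mean an iterated elementary fibration in affine hyperbolic curves (Definition~\ref{polycurve}). A polycurve is smooth, affine and aspherical, and its fundamental group is an iterated extension of finitely generated free groups.

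\begin{theorem*}[\ref{main} and \ref{homology}]
Let $X$ be a smooth variety over $F$ and let $k\geq 1$. There is a polycurve $Y$ of dimension $k$ over $F$ with a morphism $h\colon Y\to X$ such that
\begin{align*}
h_*\colon H_i(Y;\cL)\to H_i(X;\cL)\quad\text{and}\quad h^*\colon H^i(X;\cL)\to H^i(Y;\cL)
\end{align*}
are surjective, respectively injective, for all $i\leq k$ and all local systems $\cL$ of abelian groups on $X$.

If $X$ has the homotopy type of a CW complex of dimension at most $k$, then these maps are split in all degrees, and the same holds for every generalised homology or cohomology theory twisted over $X$. Moreover, $\Sigma^\infty_+h\colon\Sigma^\infty_+Y\to\Sigma^\infty_+X$ has a section.
\end{theorem*}

The second part always applies with $k=2\dim X$, and with $k=\dim X$ if $X$ is affine. The dimension of $Y$ is optimal, since an affine variety of dimension less than $k$ has no homology in degree $k$.

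As $h$ is a morphism of varieties over $F$, the embedding $h^*$ respects mixed Hodge structures and Galois actions. These structures on the cohomology of $X$ can thus be found, without semisimplification, inside the cohomology of one group.

\begin{corollary*}[\ref{groups}]
Let $X$ be a smooth variety over $F$. There is a polycurve $Y$ over $F$ such that $H^*(X;\Z)$ embeds in $H^*(\pi_1Y;\Z)$ as a ring with a mixed Hodge structure, and such that for every $m\geq 1$ there is a Galois equivariant embedding of rings
\begin{align*}
H^*_{\et}(X_{\overline F};\Z/m)\hookrightarrow H^*(\pi_1^{\et}(Y_{\overline F});\Z/m).
\end{align*}
\end{corollary*}

\begin{remark*}
For projective $X$, one may also ask for a projective $Y$. We do not settle this stronger question, nor the conjecture of \cite{BB}. Our $Y$ is affine, and it carries the fundamental class of $X$ on a real cycle, as Jouanolou's affine bundle does.
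\end{remark*}

\textbf{Outline of paper.} Sections~\ref{sec:polycurves} and~\ref{sec:curve} collect standard algebraic geometry in the form that we need: polycurves, affine models and the universal complete intersection curve. In Section~\ref{sec:splittings}, we introduce $k$-split maps and isolate the homotopy theory of the inductive step. Section~\ref{sec:moving} is the heart of the paper and verifies the hypothesis of that step. In Section~\ref{sec:tower}, we assemble the tower, derive the consequences and show that several conceivable strengthenings are false.

\medskip

\textbf{Notation and conventions.} A variety is a separated, geometrically integral scheme of finite type over $F$. Topological notions refer to the complex points with the analytic topology. A local system and its pullbacks are denoted by the same symbol.

\section{Polycurves and affine models}\label{sec:polycurves}

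In this section, we recall the aspherical varieties in question, and we replace an arbitrary smooth variety by a convenient affine one.

\subsection{Elementary fibrations}

\begin{definition}\label{polycurve}
A morphism $C\to S$ is an \emph{elementary fibration} if $C$ is the complement, in a smooth projective curve $\overline C\to S$ with geometrically connected fibres, of a divisor which is finite, \'etale and surjective over $S$. It is \emph{hyperbolic} if its fibres have negative Euler characteristic. A \emph{polycurve} of dimension $k$ is a variety $Y$ admitting a tower of hyperbolic elementary fibrations
\begin{align*}
Y=Y_k\to Y_{k-1}\to\cdots\to Y_0=\operatorname{Spec}F.
\end{align*}
\end{definition}

Hyperbolic elementary fibrations are smooth affine morphisms and are stable under base change. Over a smooth base, they are topological fibre bundles by Ehresmann's theorem. Hence a polycurve is smooth, affine and aspherical. It is also an \'etale $K(\pi,1)$: the \'etale cohomology of $Y_{\overline F}$ with finite locally constant coefficients is the continuous cohomology of $\pi_1^{\et}(Y_{\overline F})$ (\cite{Artin}, \cite[Proposition 2.8]{SS}).

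\subsection{Affine models and their compactifications}

\begin{lemma}\label{model}
Let $X$ be a smooth variety. There are smooth affine varieties $X'$ of arbitrarily large dimension, with trivial tangent bundle, admitting a morphism $X'\to X$ which is a homotopy equivalence.
\end{lemma}
\begin{proof}
By the Jouanolou--Thomason trick, there is a torsor $X_1\to X$ under a vector bundle with $X_1$ affine (\cite{Jouanolou}, \cite[Proposition 4.4]{Weibel}). Choose a vector bundle $N$ on $X_1$, of rank as large as desired, such that $TX_1\oplus N$ is trivial. Let $q\colon X'\to X_1$ be its total space. The tangent bundle of $X'$ is an extension of $q^*TX_1$ by $q^*N$, and the extension splits because $X'$ is affine.
\end{proof}

\begin{lemma}\label{compactification}
A smooth affine variety $X$ is the complement of a simple normal crossings divisor in a smooth projective variety $\Xbar$ carrying a very ample line bundle $L$ which is trivial on $X$.
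\end{lemma}
\begin{proof}
Embed $X$ as a closed subvariety of an affine space and take its projective closure. On this closure, $\mathcal O(1)$ is ample, and it is trivial on $X$. By \cite{Hironaka}, we reach a simple normal crossings compactification by blowing up finitely many centres disjoint from $X$. At each step, twist a high power of the pullback of the previous ample bundle by minus the exceptional divisor. The result is ample and still trivial on $X$. Finally, pass to a very ample power.
\end{proof}

\section{The universal complete intersection curve}\label{sec:curve}

We now set up the family of curves that will form the top floor of our tower. Fix a smooth affine variety $X$ of dimension $n\geq 2$, and choose $\Xbar$ and $L$ as in Lemma~\ref{compactification}. Let $D_1,\dots,D_l$ be the components of $D=\Xbar\smallsetminus X$. For $I\subseteq\{1,\dots,l\}$, write $D_I=\bigcap_{i\in I}D_i$, with $D_\emptyset=\Xbar$. Fix an integer $d\geq 3$ and set
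\begin{align*}
E=(L^{\otimes d})^{\oplus(n-1)},\qquad V=H^0(\Xbar,E).
\end{align*}
We regard $V$ as an affine space over $F$.

\subsection{Singular jets}

Let $J\to\Xbar$ be the bundle of $1$-jets of sections of $E$, and let $r$ be its rank. The jet of $s\in V$ at $y$ is denoted by $j^1s(y)$. A jet at $y$ has a value in $E_y$, and if this value is zero, then it has a well-defined derivative $T_y\Xbar\to E_y$.

\begin{definition}
Let $\fT_I\subseteq J$ consist of the jets at points $y\in D_I$ whose value is zero and whose derivative does not map $T_yD_I$ onto $E_y$. The set of \emph{singular jets} is the Zariski closed subset $\fT=\bigcup_I\fT_I$ of $J$.
\end{definition}

\begin{lemma}\label{dimension}
We have $\dim_\C\fT\leq r-1$.
\end{lemma}
\begin{proof}
The base $D_I$ is empty or of dimension $n-|I|$, and the vanishing of the value imposes $n-1$ conditions. The non-surjective maps $\C^{n-|I|}\to\C^{n-1}$ have codimension $c=2,1,0$ according as $|I|=0$, $|I|=1$ or $|I|\geq2$. Hence $\dim_\C\fT_I\leq r+1-|I|-c\leq r-1$.
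\end{proof}

\begin{lemma}\label{interpolation}
If $y_1,\dots,y_p\in\Xbar$ are distinct complex points and $2p\leq d+1$, then evaluation $V\to J_{y_1}\oplus\cdots\oplus J_{y_p}$ is surjective.
\end{lemma}
\begin{proof}
It suffices to find sections of $L^{\otimes d}$ with any prescribed jet at $y_1$ and with zero jet at the other points. Choose sections $\ell_1,\dots,\ell_p$ of $L$ which are non-zero at $y_1$ and satisfy $\ell_i(y_i)=0$ for $i\geq2$. As $L$ is very ample, its sections $\ell$ realise all $1$-jets at $y_1$. The products $\ell\,\ell_1^{d+1-2p}\ell_2^2\cdots\ell_p^2$ are as required.
\end{proof}

\subsection{The family}

\begin{construction}\label{family}
Let $S\subseteq V$ consist of the sections $s$ with $j^1s(y)\notin\fT$ for all $y\in\Xbar$. Its complement is Zariski closed because $\Xbar$ is proper, and has dimension less than $\dim V$ by Lemmas~\ref{dimension} and~\ref{interpolation}. Thus $S$ is a dense open subset of an affine space; in particular, it is a smooth variety with an $F$-point. Set
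\begin{align*}
\cC=\{(x,s)\in X\times S\mid s(x)=0\},
\end{align*}
and denote the projections by $e\colon\cC\to X$ and $f\colon\cC\to S$. We view the fibres $\cC_s$ of $f$ as closed subvarieties of $X$.
\end{construction}

\begin{lemma}\label{elementary}
The morphism $f$ is a hyperbolic elementary fibration, and $\pi_1\cC_s\to\pi_1X$ is surjective for every $s\in S$.
\end{lemma}
\begin{proof}
Let $\overline\cC\subseteq\Xbar\times S$ be the zero scheme of the universal section. By the Jacobian criterion and the definition of $\fT$, it is a smooth projective curve over $S$, it meets each $D_i\times S$ in a scheme which is finite \'etale over $S$, and it misses $D_I\times S$ for $|I|\geq2$. Since $X$ is affine, $D$ is non-empty, so each fibre of $f$ has $d^{n-1}(L^{n-1}\cdot D)\geq3$ punctures.

A general hyperplane section of a smooth connected quasi-projective variety of dimension at least $2$ is connected, and its inclusion is surjective on fundamental groups (\cite[Part II, \S 5.1]{GM}). Applying this $n-1$ times in the embedding given by $L^{\otimes d}$, we find an $s\in S$ such that $\cC_s$ is connected and $\pi_1\cC_s\to\pi_1X$ is surjective. The same then holds for every $s$, since $f$ is a topological fibre bundle over a connected base.
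\end{proof}

\section{Stable splittings}\label{sec:splittings}

Our induction changes both the variety and the coefficients. It is therefore convenient to prove a statement which covers all coefficient systems simultaneously, and local systems of spectra provide the language for this. In this section, we work in the $\infty$-category of spaces, so fibres, pullbacks and colimits are meant in the homotopical sense. We refer to \cite{ABG} for the formalism.

\subsection{Local systems of spectra}

For a space $X$, let $\Sp_X=\operatorname{Fun}(X,\Sp)$, and write $[-,-]$ for homotopy classes of maps in $\Sp_X$. An object is \emph{$m$-connective} if its values have no homotopy groups in degrees less than $m$. For a map $g\colon Z\to X$, restriction $g^*$ has a left adjoint $g_!$. Applying $g_!$ to the constant sphere spectrum gives an object
\begin{align*}
\bS_X[Z]\in\Sp_X,\qquad x\mapsto\Sigma^\infty_+(Z\times_X\{x\}).
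\end{align*}
The functor $Z\mapsto\bS_X[Z]$ preserves colimits. Given maps $X\xleftarrow{e}C\xrightarrow{f}S$, comparison of fibres gives an equivalence
\begin{equation}\label{basechange}
e_!f^*\bS_S[Z]\simeq\bS_X[C\times_SZ],
\end{equation}
naturally in the space $Z$ over $S$.

An object $\cE\in\Sp_X$ defines twisted homology and cohomology theories for spaces over $X$:
\begin{equation}\label{twisted}
\cE_i(Z)=\pi_i\varinjlim_X(\bS_X[Z]\otimes\cE),\qquad \cE^i(Z)=[\bS_X[Z],\Sigma^i\cE].
\end{equation}
Local systems of abelian groups, viewed as Eilenberg--MacLane spectra, give ordinary homology and cohomology with local coefficients.

\begin{lemma}\label{obstruction}
Let $K$ be a CW complex of dimension at most $k$ with a map to $X$. If the cofibre of a map $\cE\to\cE'$ in $\Sp_X$ is $(k+2)$-connective, then $[\bS_X[K],\cE]\to[\bS_X[K],\cE']$ is bijective.
\end{lemma}
\begin{proof}
If $\cQ$ is $(k+1)$-connective, then $[\bS_X[K],\cQ]=0$. Indeed, this is the set of homotopy classes of sections of a fibration over $K$ with the $k$-connected fibres $\Omega^\infty\cQ_x$. Apply this to the cofibre and to its desuspension.
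\end{proof}

\begin{lemma}\label{hurewicz}
Let $Z_0\to Z$ be a map of spaces over a connected space $X$. If $H_i(Z,Z_0;\cL)=0$ for all $i<m$ and all local systems $\cL$ on $X$, then the cofibre $\cQ$ of $\bS_X[Z_0]\to\bS_X[Z]$ is $m$-connective.
\end{lemma}
\begin{proof}
The cofibre is $0$-connective. If it is $q$-connective with $q<m$, then (\ref{twisted}) gives $H_0(X;\pi_q\cQ\otimes\cL)\cong H_q(Z,Z_0;\cL)=0$. For $\cL=\Z[\pi_1(X,x)]$, the left hand side is $\pi_q\cQ_x$. Hence $\cQ$ is $(q+1)$-connective.
\end{proof}

\subsection{Split maps and the inductive step}

\begin{definition}
A map $Z\to X$ is \emph{$k$-split} if, for every map $K\to X$ from a CW complex of dimension at most $k$, the induced map $\bS_X[K]\to\bS_X[X]$ factors up to homotopy through $\bS_X[Z]\to\bS_X[X]$.
\end{definition}

\begin{observation}\label{easy}
The inclusion of a point in a connected space is $0$-split. If $Z\to X'$ is $k$-split and $g\colon X'\to X$ has $(k-1)$-connected fibres, then $Z\to X$ is $k$-split: lift $K$ to $X'$ and apply $g_!$ to the resulting factorisation.
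\end{observation}

The following proposition explains how one gains a degree.

\begin{proposition}\label{step}
Let $X\xleftarrow{e}C\xrightarrow{f}S$ be maps of spaces with $X$ and $S$ connected, let $s_0\in S$ and let $k\geq1$. Assume that:
\begin{enumerate}[label=(\roman*)]
\item the fibre of $f$ over $s_0$ is connected, and its fundamental group surjects onto $\pi_1X$;
\item for every map $u\colon K\to X$ from a CW complex of dimension at most $k$, the map $\bS_X[K]\to\bS_X[X\times S]$ induced by $(u,s_0)$ factors up to homotopy through the map $\bS_X[C]\to\bS_X[X\times S]$ induced by $(e,f)$.
\end{enumerate}
If $Z\to S$ is $(k-1)$-split, then $C\times_SZ\to X$ is $k$-split.
\end{proposition}
\begin{proof}
For a space $A$ over $S$, define $\Phi(A)$ by the cofibre sequence
\begin{align*}
\bS_X[C\times_SA]\longrightarrow\bS_X[X\times A]\longrightarrow\Phi(A).
\end{align*}
The functor $\Phi$ preserves colimits. The value of $\Phi(\{s_0\})$ at $x$ is the cofibre of $\Sigma^\infty_+P\to\bS$, where $P$ is the fibre over $x$ of $C\times_S\{s_0\}\to X$. By (i), $P$ is connected, so $\Phi(\{s_0\})$ is $2$-connective.

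Choose a CW model of $S$ with $s_0$ as a vertex, and let $S'$ be its $(k-1)$-skeleton. Since $S$ is connected, attaching a $j$-cell over $S$ induces on $\Phi$ a map with cofibre $\Sigma^j\Phi(\{s_0\})$. All cells outside $S'$ have $j\geq k$, so the cofibre of $\Phi(S')\to\Phi(S)$ is $(k+2)$-connective.

Now let $u\colon K\to X$ be as in (ii), and let $\iota\colon\bS_X[K]\to\bS_X[X\times S']$ be induced by $(u,s_0)$. By (ii), $\iota$ becomes null in $\Phi(S)$. By Lemma~\ref{obstruction}, it is already null in $\Phi(S')$, so it lifts to $\bS_X[C\times_SS']$. Projecting to $X$, we see that $\bS_X[K]\to\bS_X[X]$ factors through $\bS_X[C\times_SS']\to\bS_X[X]$.

Finally, as $Z\to S$ is $(k-1)$-split, the map $\bS_S[S']\to\bS_S[S]$ factors through $\bS_S[Z]$. Applying $e_!f^*$ and using (\ref{basechange}), we find that $\bS_X[C\times_SS']\to\bS_X[C]$ factors through $\bS_X[C\times_SZ]$. Combining the two factorisations proves the claim.
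\end{proof}

\section{Passing a curve through a moving point}\label{sec:moving}

In this section, we verify condition (ii) of Proposition~\ref{step} for the family of Construction~\ref{family}. We first record a vanishing statement for complements of discriminants, and we then apply it to a deformation from algebraic to continuous sections of $J$.

\subsection{A vanishing lemma}

The lemma below is a sheaf-theoretic form of Vassiliev's resolution (\cite{Vassiliev}, cf.~\cite{Aumonier}). Dimensions are real unless marked otherwise. We use standard properties of semi-algebraic sets (\cite[Chapters 2 and 9]{BCR}); in particular, images under semi-algebraic maps and closures are again semi-algebraic, of no larger dimension. Sheaves on a locally compact space of dimension $a$ have no compactly supported cohomology above degree $a$, and the stalks of a derived direct image with proper supports are the compactly supported cohomology of the fibres (\cite[Chapters II and III]{KS}).

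Let $W$ be a locally compact semi-algebraic set of dimension $w$, let $M$ be a compact semi-algebraic set of dimension $\mu$, and let $\Sigma\subseteq W\times M$ be closed and semi-algebraic. Write $\Sigma(z)\subseteq M$ for its fibre over $z\in W$, and consider the open set
\begin{align*}
G=\{z\in W\mid\Sigma(z)=\emptyset\}.
\end{align*}
For $p\geq0$, let $\Sigma_p$ be the space of pairs consisting of a point $z\in W$ and a $p$-element subset of $\Sigma(z)$, so that $\Sigma_0=W$. It is the quotient of a locally closed semi-algebraic subset of $W\times M^p$ by a free action of the symmetric group, and so it carries a sign local system $\sgn$.

\begin{lemma}\label{vanishing}
Let $\cL$ be a local system on $W$, and let $N\geq0$ and $m$ be integers with $2m\geq N(\mu+2)+2$. Suppose that for $0\leq p\leq m$,
\begin{align*}
\dim\Sigma_p\leq w-2p\quad\text{and}\quad H^*_c(\Sigma_p;\cL\otimes\sgn)=0.
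\end{align*}
Then $H^j_c(G;\cL)=0$ for all $j\geq w-N$.
\end{lemma}
\begin{proof}
Let $W_\infty\subseteq W$ be the closure of the image of $\Sigma_m$. It has dimension at most $w-2m$ and is disjoint from $G$. Over $W^\circ=W\smallsetminus W_\infty$, every fibre $\Sigma(z)$ has fewer than $m$ points. Let $\rho_p\colon\Sigma_p^\circ\to W^\circ$ be the part of $\Sigma_p$ over $W^\circ$, and set
\begin{align*}
\cK^p=(\rho_p)_!(\cL\otimes\sgn).
\end{align*}

The $p$-fold fibre power of $\Sigma$ over an open set $U\subseteq W^\circ$ is proper over $U$. Extension by zero therefore identifies $\cK^p(U)$ with the sections of $\cL$ on this fibre power which are alternating, that is, which change sign under transpositions and vanish at tuples with a repeated entry. The alternating sum of the pullbacks along the projections thus defines a differential $\cK^p\to\cK^{p+1}$. The stalk of $\cK^\bullet$ at $z$ is the augmented cochain complex, with coefficients in $\cL_z$, of the simplex with vertex set $\Sigma(z)$. It is exact if $z\notin G$, and it is $\cL_z$ in degree zero if $z\in G$. Hence $\cK^0\to\cdots\to\cK^{m-1}$ resolves the extension by zero of $\cL|_G$. Since $\rho_p$ has finite fibres, we obtain a spectral sequence
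\begin{align*}
E_1^{p,q}=H^q_c(\Sigma_p^\circ;\cL\otimes\sgn)\ \Longrightarrow\ H_c^{p+q}(G;\cL),\qquad 0\leq p<m.
\end{align*}

We show that $E_1^{p,q}=0$ whenever $p+q\geq w-N$. If $p>N$, then $q>w-2p\geq\dim\Sigma_p^\circ$, and we are done. If $p\leq N$, then $q\geq w-2N$, and the closed subset $\Sigma_p\smallsetminus\Sigma_p^\circ$ has dimension at most
\begin{align*}
\dim W_\infty+p\mu\leq w-2m+N\mu\leq w-2N-2\leq q-2.
\end{align*}
By the long exact sequence for compact supports, $E_1^{p,q}$ then injects into $H_c^q(\Sigma_p;\cL\otimes\sgn)=0$.
\end{proof}

\subsection{The lifting theorem}

We return to the notation of Section~\ref{sec:curve} and work with complex points throughout.

\begin{theorem}\label{lifting}
Let $k\geq1$. Suppose that the tangent bundle of $X$ is trivial, that $2n-3\geq k$, and that $d\geq2(k+1)(n+1)+3$. Let $s_0\in S$, and let $u\colon K\to X$ be a map from a CW complex of dimension at most $k$. Then the map $\bS_X[K]\to\bS_X[X\times S]$ induced by $(u,s_0)$ factors up to homotopy through $\bS_X[\cC]\to\bS_X[X\times S]$.
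\end{theorem}
\begin{proof}
\emph{Step 1: moving $K$ off the curve.} The curve $\cC_{s_0}$ is a closed submanifold of $X$ of real codimension $2n-2>k$, so $u$ is homotopic to a map into its complement. This complement is a locally compact semi-algebraic set, so it deformation retracts onto a compact subset. We may therefore assume that $u$ takes values in an open semi-algebraic set $B\subseteq X$ whose closure in $X$ is compact and disjoint from $\cC_{s_0}$.

Embed $X$ as a closed subvariety of an affine space, and measure distances there. Choose $\varepsilon>0$ such that the closed $\varepsilon$-neighbourhood of $B$ in $X$, which is compact, is still disjoint from $\cC_{s_0}$.

\smallskip

\emph{Step 2: a family of continuous sections.} Trivialise $E$ over $X$. A jet at $y\in X$ is then a pair $(b,\beta)$ with $b\in\C^{n-1}$ and $\beta\colon T_yX\to\C^{n-1}$ linear. It is singular exactly when $b=0$ and $\beta$ is not surjective. Since $TX$ is trivial, there is a surjection $\omega\colon TX\to X\times\C^{n-1}$ of algebraic vector bundles. Set $\xi(y)=(0,\omega_y)$. This is a non-singular jet with value zero. We join $j^1s_0(y)$ to $\xi(y)$ by the path
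\begin{align*}
\gamma_y(\lambda)=\begin{cases}
\big(s_0(y),\ (1-\lambda)(ds_0)_y+\lambda\omega_y\big)&0\leq\lambda\leq1,\\
\big((2-\lambda)s_0(y),\ \omega_y\big)&1\leq\lambda\leq2.
\end{cases}
\end{align*}
If $s_0(y)\neq0$, then this path avoids $\fT$.

For $x\in B$ and $t\geq0$, define a section $\varphi_{x,t}$ of $J$ by
\begin{align*}
\varphi_{x,t}(y)=\gamma_y\Big(\min(t,1)\cdot\max\big(0,\,2-2|x-y|/\varepsilon\big)\Big)\quad\text{for }y\in X,
\end{align*}
and by $\varphi_{x,t}(y)=j^1s_0(y)$ for $y\in D$. It agrees with $j^1s_0$ outside the $\varepsilon$-neighbourhood of $B$. Hence $\varphi$ is continuous and semi-algebraic on $B\times[0,\infty)\times\Xbar$, and it satisfies
\begin{equation}\label{formal}
\varphi_{x,t}(y)\notin\fT,\qquad\varphi_{x,0}=j^1s_0,\qquad\varphi_{x,1}(x)=\xi(x)
\end{equation}
for all $x$, $t$ and $y$.

\smallskip

\emph{Step 3: two discriminant complements.} We perturb these sections by algebraic ones, once freely and once with the jet at $x$ prescribed. Set
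\begin{align*}
W'&=B\times[0,\infty)\times V,\\
W&=\{(x,t,v)\in W'\mid\varphi_{x,t}(x)+j^1v(x)=\xi(x)\},\\
\Sigma'&=\{(x,t,v,y)\in W'\times\Xbar\mid\varphi_{x,t}(y)+j^1v(y)\in\fT\},
\end{align*}
and $\Sigma=\Sigma'\cap(W\times\Xbar)$. Let $G'\subseteq W'$ and $G=G'\cap W$ be the open sets over which $\Sigma'$, respectively $\Sigma$, has empty fibre. All these spaces map to $X$ by the coordinate $x$.

A continuous splitting of the surjection $B\times V\to J|_B$ identifies $W$ with the product of $[0,\infty)$ and a complex vector bundle over $B$. Thus $G'$ and $G$ are oriented manifolds with boundary, of dimensions
\begin{align*}
w'=2n+1+2\dim_\C V\quad\text{and}\quad w=w'-2r,
\end{align*}
and their boundaries are given by $t=0$. We claim that for every local system $\cL$ on $X$,
\begin{equation}\label{relative}
H_i(G',\partial G';\cL)=0=H_i(G,\partial G;\cL)\quad\text{for all }i\leq k+1.
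\end{equation}
By Poincar\'e--Lefschetz duality, these groups are $H_c^{w'-i}(G';\cL)$ and $H_c^{w-i}(G;\cL)$. It therefore suffices to check the hypotheses of Lemma~\ref{vanishing} with
\begin{align*}
M=\Xbar,\qquad\mu=2n,\qquad N=k+1,\qquad m=(k+1)(n+1)+1.
\end{align*}
Our assumption on $d$ says that $2(m+1)\leq d+1$, so Lemma~\ref{interpolation} applies to any $m+1$ or fewer distinct points.

Let $0\leq p\leq m$. Let $Q_p$ be the space of pairs $(x,\{\theta_1,\dots,\theta_p\})$, where $x\in B$ and the $\theta_i\in\fT$ lie over distinct points $y_i\in\Xbar$. By Lemma~\ref{dimension}, $\dim Q_p\leq2n+2p(r-1)$. Recording the singular jets $\theta_i=\varphi_{x,t}(y_i)+j^1v(y_i)$ defines maps $\Sigma'_p\to Q_p$ and $\Sigma_p\to Q_p$. A fibre of the first map is
\begin{align*}
\{(t,v)\mid j^1v(y_i)=\theta_i-\varphi_{x,t}(y_i)\text{ for all }i\}\cong[0,\infty)\times\C^{\dim_\C V-pr},
\end{align*}
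by Lemma~\ref{interpolation}. For the second map, we impose the further equation $j^1v(x)=\xi(x)-\varphi_{x,t}(x)$. If some $y_i$ equals $x$, then the fibre is empty, because $\xi(x)\notin\fT$. Otherwise, it is homeomorphic to $[0,\infty)\times\C^{\dim_\C V-(p+1)r}$.

Adding dimensions gives $\dim\Sigma'_p\leq w'-2p$ and $\dim\Sigma_p\leq w-2p$. Moreover, the local system $\cL\otimes\sgn$ is pulled back from $Q_p$, and every non-empty fibre is a closed half-space, which has no compactly supported cohomology with constant coefficients. The derived direct images of $\cL\otimes\sgn$ with proper supports on $Q_p$ therefore vanish, and so do $H^*_c(\Sigma'_p;\cL\otimes\sgn)$ and $H_c^*(\Sigma_p;\cL\otimes\sgn)$. This proves (\ref{relative}).

\smallskip

\emph{Step 4: conclusion.} By (\ref{relative}) and Lemmas~\ref{hurewicz} and~\ref{obstruction}, the horizontal maps in the commutative square
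\begin{align*}
\begin{array}{ccc}
{[\bS_X[K],\bS_X[\partial G]]}&\longrightarrow&{[\bS_X[K],\bS_X[G]]}\\[3pt]
\big\downarrow&&\big\downarrow\\[3pt]
{[\bS_X[K],\bS_X[\partial G']]}&\longrightarrow&{[\bS_X[K],\bS_X[G']]}
\end{array}
\end{align*}
are bijective. By (\ref{formal}), the formula $z_t(a)=(u(a),t,0)$ defines a homotopy $z_t\colon K\to G'$ over $X$, where $z_0$ lands in $\partial G'$ and $z_1$ lands in $G$. Let $\sigma\colon\bS_X[K]\to\bS_X[\partial G]$ be the preimage of $z_1$ under the upper bijection. The images of $\sigma$ and $z_0$ agree in the lower right corner, and hence in the lower left corner.

Finally, since $\varphi_{x,0}=j^1s_0$, the map $(x,0,v)\mapsto(x,s_0+v)$ identifies $\partial G'$ with $B\times S$. It takes $z_0$ to $(u,s_0)$. It takes $\partial G$ into $\cC$, because $\xi(x)$ has value zero. The composite of $\sigma$ with $\bS_X[\partial G]\to\bS_X[\cC]$ is thus the required lift.
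\end{proof}

\section{Constructing the hyperbolisation}\label{sec:tower}

It remains to iterate. The polycurve is built from the top down: the curves in its top floor map to $X$, those in the next floor map to a space of curves on an affine model of $X$, and so on.

\subsection{The tower of curves}

\begin{theorem}\label{main}
Let $X$ be a smooth variety over $F$ and let $k\geq1$. There is a polycurve $Y$ of dimension $k$ over $F$ with a $k$-split morphism $h\colon Y\to X$.
\end{theorem}
\begin{proof}
We argue by induction on $k$, for all $X$ simultaneously. By Lemma~\ref{model} and Observation~\ref{easy}, we may assume that $X$ is affine with trivial tangent bundle and that its dimension $n$ satisfies $2n-3\geq k$. Choose $d$ as in Theorem~\ref{lifting}, and let $X\leftarrow\cC\to S$ be the family of Construction~\ref{family}. It satisfies the two conditions of Proposition~\ref{step}, by Lemma~\ref{elementary} and Theorem~\ref{lifting}.

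There is a polycurve $Y'$ of dimension $k-1$ with a $(k-1)$-split morphism $Y'\to S$. For $k=1$, take any $F$-point of $S$. For $k>1$, apply the inductive hypothesis to the smooth variety $S$. Now set $Y=\cC\times_SY'$. By Lemma~\ref{elementary}, this is a polycurve of dimension $k$. Since $\cC\to S$ is a fibre bundle, $Y$ is also the homotopy pullback. Hence $Y\to\cC\to X$ is $k$-split by Proposition~\ref{step}.
\end{proof}

\subsection{Consequences}

We first translate the theorem into statements about homology and cohomology.

\begin{corollary}\label{homology}
Let $h\colon Y\to X$ be as in Theorem~\ref{main}.
\begin{enumerate}
\item For every local system $\cL$ on $X$ and every $i\leq k$, the map $H_i(Y;\cL)\to H_i(X;\cL)$ is surjective, and $H^i(X;\cL)\to H^i(Y;\cL)$ is injective.
\item Suppose that $X$ has the homotopy type of a CW complex of dimension at most $k$. Then $\cE_*(Y)\to\cE_*(X)$ is split surjective and $\cE^*(X)\to\cE^*(Y)$ is split injective, naturally in $\cE\in\Sp_X$. Moreover, $\Sigma^\infty_+h$ has a section.
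\end{enumerate}
\end{corollary}
\begin{proof}
Let $K$ be the $k$-skeleton of a CW model of $X$. For $i\leq k$, the map $H_i(K;\cL)\to H_i(X;\cL)$ is surjective and $H^i(X;\cL)\to H^i(K;\cL)$ is injective. By (\ref{twisted}), they factor through $h_*$ and $h^*$, respectively. This proves the first part. In the second part, we may take $K\simeq X$, so $\bS_X[Y]\to\bS_X[X]$ has a section. Now apply (\ref{twisted}), or take the colimit over $X$ for the last claim.
\end{proof}

If $X$ is projective of dimension $n$ and $k=2n$, then the fundamental class of $X$ lifts to $H_{2n}(Y;\Z)$. In particular, $h$ is then surjective.

\begin{corollary}\label{groups}
Let $h\colon Y\to X$ be as in Theorem~\ref{main} with $k=2\dim X$. Then $h^*$ embeds $H^*(X;\Z)$ in $H^*(Y;\Z)=H^*(\pi_1Y;\Z)$, compatibly with products and mixed Hodge structures. For every finite locally constant \'etale sheaf $\cL$ of abelian groups on $X$, it gives a $\operatorname{Gal}(\overline F/F)$-equivariant embedding
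\begin{align*}
H^*_{\et}(X_{\overline F};\cL)\hookrightarrow H^*(\pi_1^{\et}(Y_{\overline F});\cL).
\end{align*}
\end{corollary}
\begin{proof}
Injectivity follows from Corollary~\ref{homology} and the comparison of \'etale and singular cohomology (\cite{Artin}). The targets are the cohomology of $Y$ because $Y$ is a $K(\pi,1)$ in both senses. The compatibilities hold for any morphism of varieties over $F$.
\end{proof}

The splittings in Corollary~\ref{homology} are topological, and we do not claim that they respect these additional structures.

Since the dimension of $Y$ equals the degree in question, we can also realise cohomology of any degree through first cohomology groups of curves.

\begin{corollary}
Let $h\colon Y\to X$ be as in Theorem~\ref{main}, and let $f_j\colon Y_j\to Y_{j-1}$ be the maps in the tower of $Y$. For every local system $\cL$ on $X$, pullback along $h$ gives an embedding
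\begin{align*}
H^k(X;\cL)\hookrightarrow H^1\big(Y_1;R^1f_{2*}\cdots R^1f_{k*}\cL\big).
\end{align*}
\end{corollary}
\begin{proof}
The fibres of $f_j$ have no cohomology above degree $1$, and local systems on the affine variety $Y_{j-1}$ have none above degree $j-1$. The Leray spectral sequences therefore identify the right hand side with $H^k(Y;\cL)$.
\end{proof}

\subsection{Sharpness}

We end by showing that the form of the theorem is forced in several respects.

\begin{remark}
Smoothness of $X$ cannot be dropped. A morphism from a smooth variety to a nodal cubic is either constant or lifts to the normalisation $\mathbb P^1$, so it is zero on $H_1$. Nor can $h$ be a homology isomorphism in general: the fundamental group of a polycurve of positive dimension surjects onto a non-abelian free group, so its first Betti number is at least $2$.
\end{remark}

For projective $X$, it is clear that $Y$ cannot be an open subset of $X$. Chern classes show that open subsets do not suffice for affine $X$ either.

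\begin{example}
Over $\C$, the homogeneous space $Q=\mathrm{Sp}_4/(\mathrm{SL}_2\times\mathrm{SL}_2)$ is a smooth affine quadric in $\mathbb A^5$, so its tangent bundle is stably trivial. It is homotopy equivalent to $\mathbb{HP}^1=S^4$. Let $X$ be the total space of the tautological rank $2$ bundle on $Q$, whose second Chern class generates $H^4(Q;\Z)$. Then $X$ is smooth and affine, $H^2(X;\Z)=0$, and $c_2(TX)$ generates $H^4(X;\Z)\cong\Z$.

Let $U\subseteq X$ be an open subset which is an iterated elementary fibration. Its tangent bundle is an iterated extension of line bundles. These extend to the smooth variety $X$, so their first Chern classes vanish. Hence $c_2(TX)|_U=0$, and $H^4(X;\Z)\to H^4(U;\Z)$ is zero for every such $U$.
\end{example}

\end{document}
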